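\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\TDiff}{TDiff}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Diffeomorphism groups of indefinite 4-manifolds]{Failure of finiteness for diffeomorphism groups of indefinite 4-manifolds}
\author{Claude}
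\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the finiteness properties of diffeomorphism groups known in high dimensions fail for every closed simply connected smooth 4-manifold with indefinite intersection form and $|\sigma|\geq 9$, whatever its smooth structure. When $|\sigma|\leq 8$ and $b_2\geq 3$ they fail as soon as there are one or two embedded spheres of square $\pm1$ or $\pm2$, which covers all the standard indefinite manifolds. We also prove that $\pi_1\Diff(\CP\# q\CPb)$ has a $\Z^\infty$ summand for every $q\geq 2$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Throughout, $X$ is a closed, connected, oriented smooth 4-manifold with $H_1(X;\Z)=0$, and $L=H^2(X;\Z)\cong H_2(X;\Z)$ is its intersection lattice, of signature $\sigma$. The group $\Diff(X)$ of orientation-preserving diffeomorphisms acts on $L$. Write $\Gamma(X)\subset O(L)$ for the image of this action, $\TDiff(X)$ for its kernel, and $\Diff_0(X)$ for the identity component.

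\begin{definition}
We say that $X$ has finite type if both of the following hold.
\begin{itemize}
\item[(I)] $\Gamma(X)$ has finite index in $O(L)$.
\item[(II)] $H_j(B\TDiff(X);\Q)$ is finite dimensional for every $j$.
\end{itemize}
\end{definition}

This is the behavior that high dimensions predict. For a closed simply connected manifold of even dimension at least six, Sullivan \cite{Su} showed that the mapping class group acts on cohomology through an arithmetic group, with finitely generated virtually nilpotent kernel. The higher homotopy groups of the diffeomorphism group are finitely generated as well \cite{Ku,BKK}. Together these facts give the analogue of (II). In dimension four, (I) holds for homeomorphisms of simply connected manifolds by Freedman's theorem \cite{Fr}.

Gauge theory has produced many 4-manifolds which do not have finite type; see Konno's survey \cite{Ko2}. Friedman and Morgan \cite{FM} found that (I) fails when $b^+=1$ and $b^-\geq10$. Infinitely generated homotopy or homology groups were found by Ruberman \cite{Ru}, Baraglia \cite{Ba2}, Lin \cite{Lin}, Konno \cite{Ko1}, Auckly--Ruberman \cite{AR} and Baraglia--Tomlin \cite{BT}. These latter results concern particular manifolds, and they rely on knowing the gauge theoretic invariants of a building block such as an elliptic surface. They leave open whether the failure is special to such examples or is the rule. We show that it is the rule, and our argument needs no knowledge of the Seiberg--Witten invariants of $X$.

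To state the result, call a smoothly embedded sphere in $X$ a \emph{twisting sphere} if its square is $\pm1$ or $\pm2$, and put
\begin{equation}\label{kr}
k=\min(b^+,b^-),\qquad
r=\begin{cases}0&\text{if } |\sigma|\geq 9,\\ 1&\text{if } 1\leq|\sigma|\leq 8,\\ 2&\text{if }\sigma=0.\end{cases}
\end{equation}

\begin{theorem}\label{main}
Suppose that $L$ is indefinite of rank at least $3$ and that $X$ contains $r$ disjoint twisting spheres. If $\Gamma(X)$ has finite index in $O(L)$, then
$$\dim H_j(B\TDiff(X);\Q)=\infty\quad\text{for some } j\leq k-1+2r .$$
In particular, $X$ does not have finite type.
\end{theorem}

The condition on $L$ says exactly that $O(L)$ is infinite. For $|\sigma|\geq9$ no sphere is required, so the theorem applies to every smooth structure. For instance, it applies to every simply connected spin 4-manifold of non-zero signature. For small signature it applies to all the standard manifolds, such as $\#^g(S^2\times S^2)$ with $g\geq2$.

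In many cases the failure can be located in the identity component.

\begin{theorem}\label{homotopy}
Let $X=p\CP\# q\CPb$ with $p\geq 1$ and $q\geq 2p$.

a) The group $\pi_i\Diff(X)$ has infinite rank for some $i$ with $1\leq i\leq p$.

b) If $p=1$, then $\pi_1\Diff(X)$ has a direct summand which is free abelian of infinite rank.
\end{theorem}

Lin \cite{Lin} obtained such a summand for elliptic surfaces, the smallest of which is $\CP\#9\CPb$. Part b) brings the second Betti number down from $10$ to $3$ and includes the del Pezzo surfaces of degree at most seven.

In Section \ref{applications} we also draw consequences for mapping class groups when $b^+=2$, and for the Nielsen realization problem.

Some comments on the method and on its limits are in order.

The closest result valid for all smooth structures is due to Baraglia \cite{Ba1}: for simply connected $X$ with $|\sigma|>8$, the inclusion of $\Diff(X)$ into the homeomorphism group is not a weak equivalence. The obstruction used there is a single class with $\Z/2$ coefficients. Ours is rational, survives passage to subgroups of finite index, and forces infinite generation.

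The proof plays a non-zero wall crossing number against the vanishing of the invariant in two chambers. The same pattern underlies the genus bounds in \cite{KM} and \cite{DHL}. Our two chambers are the constant chamber and the zero chamber, which are compared in \cite{BT} when $b^+=2$. We cross the wall along a flat in the symmetric space of $O(L)$. Flats transverse to walls go back to Millson--Raghunathan \cite{MR}, and Tshishiku \cite{Ts} applied them to manifold bundles. Lemma \ref{duality}, which turns finiteness into a cycle lying over the flat, is a version for $\Z^k$ of Milnor's duality for infinite cyclic covers \cite{Mi}.

We prove nothing about manifolds for which $O(L)$ is finite. Nor does Theorem \ref{main} reach a smooth structure with $|\sigma|\leq8$ that lacks the required spheres; see Conjecture \ref{conj}.

\section{Adapted subgroups and the index class}

Reversing the orientation does not affect Theorem \ref{main}. So from now on $L$ has signature type $(k,n)$ with $1\leq k\leq n$ and $n\geq2$.

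\subsection{Walls and flats}

Let $V=L\otimes\R$, and let $\Gr$ be the space of $k$-dimensional positive definite subspaces of $V$. It is the symmetric space of $O(V)$, so any two of its points are joined by a unique geodesic. For $H\in\Gr$ and $x\in V$, let $x_H$ be the orthogonal projection of $x$ to $H$.

Fix $H_0\in\Gr$ and identify it with $\R^k$. Orthogonal projection $H\to H_0$ is an isomorphism for every $H\in\Gr$, and this trivializes the tautological bundle. For $c\in L$ let
$$w_c:\Gr\to\R^k$$
be the section $H\mapsto c_H$ in this trivialization. Its zero set is the wall of $c$.

\begin{definition}
A subgroup $\Lambda\subset O(L)$ is adapted to $c\in L$ if there are mutually orthogonal planes $P_1,\dots,P_k\subset V$ of signature type $(1,1)$ with the following properties.
\begin{itemize}
\item $\Lambda$ is generated by $t_1,\dots,t_k$, where $t_i$ is the identity on $P_i^\perp$ and is a non-trivial element of the identity component of $O(P_i)$.
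\item The component of $c$ in each $P_i$ has negative square.
\end{itemize}
\end{definition}

We use the $t_i$ to identify $\Lambda$ with $\Z^k$, which acts on $\R^k$ by translations. Adapted subgroups are plentiful. The proof of the next lemma is elementary and is given in the Appendix.

\begin{lemma}\label{exist}
Let $\Gamma\subset O(L)$ have finite index, let $c_0\in L$ have negative square, and let $S_1,\dots,S_r\in L$ have non-zero squares. Then there are $c\in\Gamma c_0$ and a subgroup $\Lambda\subset\Gamma$ adapted to $c$ such that $|c\cdot S_j|>2$ for all $j$.
\end{lemma}

\begin{lemma}\label{flat}
Let $\Lambda$ be adapted to $c$.
\begin{enumerate}
\item For a suitable choice of $H_0$ there is an equivariant map $\cF:\R^k\to\Gr$ such that $w_c\circ\cF$ is a homeomorphism of $\R^k$ fixing $0$.
\item As $\lambda\to\infty$ in $\Lambda$ we have $|c_{\lambda H}|\to\infty$, uniformly for $H$ in a compact subset of $\Gr$.
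\end{enumerate}
\end{lemma}

\begin{proof}
Choose an orthogonal basis $p_i,q_i$ of $P_i$ with $p_i^2=1$ and $q_i^2=-1$, such that the component of $c$ is $a_iq_i$. Then $a_i\neq0$, and $t_ip_i=\cosh(\ell_i)p_i+\sinh(\ell_i)q_i$ for some $\ell_i\neq0$. Let $\cF(x)$ be the span of the vectors
$$\cosh(\ell_ix_i)p_i+\sinh(\ell_ix_i)q_i,\qquad 1\leq i\leq k,$$
and take $H_0=\cF(0)$ with the basis $p_1,\dots,p_k$. The $i$-th coordinate of $w_c(\cF(x))$ is $-a_i\sinh(\ell_ix_i)\cosh(\ell_ix_i)$. This gives (1).

For (2), note that $|c_{\lambda H}|=|(\lambda^{-1}c)_H|$. The $\lambda^{-1}c$ are distinct lattice vectors, all of square $c^2$. The claim follows because $x\mapsto 2|x_H|^2-x^2$ is a positive definite form which depends continuously on $H$.
\end{proof}

\subsection{Families and their index class}

A \emph{marked family} is a bundle $\pi:E\to B$ with fiber $X$ and structure group $\TDiff(X)$, so that the second cohomology of each fiber is identified with $L$. When $B$ is a compact manifold we take the family, and any fiberwise metric on it, to be smooth. This can always be arranged by approximation.

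Let $c\in L$ be characteristic. A \emph{lift} of $c$ is a spin$^c$ structure on the vertical tangent bundle $T^v$ whose first Chern class $\tilde c$ restricts to $c$ on the fibers. The fiberwise Dirac operators of a lift have an index $\cD$ of virtual rank $(c^2-\sigma)/8$. By the families index theorem \cite{AS},
\begin{equation}\label{index}
\ch\cD=\pi_!\big(e^{\tilde c/2}\hat A(T^v)\big).
\end{equation}
We write $s_r\in H^{2r}(B;\Q)$ for the $r$-th Chern class of $-\cD$. In particular $s_0=1$.

Fix a disc $D\subset X$. For a subgroup $\cG\subset\Diff(X)$, let $\cG_D$ consist of the elements fixing $D$ pointwise. Since $H_1(X;\Z)=0$, the class $c$ determines a spin$^c$ structure on $X$, so every element of $\TDiff(X)_D$ lifts to that structure. The lifts which are the identity over the center of $D$ form a torsor over the group of based maps $X\to S^1$, and this group is contractible. Hence a family with structure group $\TDiff(X)_D$ has a canonical lift of $c$, for which $\tilde c$ vanishes on the section given by the center of $D$. Through \eqref{index} we obtain a universal class
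$$s_r(c)\in H^{2r}(B\TDiff(X)_D;\Q).$$

\subsection{Twisting loops}

To detect $s_r(c)$ we use the loops of diffeomorphisms associated with twisting spheres. Such loops were studied by Smirnov \cite{Sm} and Lin \cite{Lin}.

Let $S$ be a twisting sphere of square $e$. Identify a neighborhood $N$ of $S$, disjoint from $D$, with the unit normal disc bundle. Each circle bundle inside $N$ is $S^3/\Z_{|e|}$. Since $|e|\leq2$, the group $Sp(1)$ acts on it by left multiplication, and $e^{it}\in Sp(1)$ rotates the fibers through the angle $|e|t$. The loop $e^{it}$, $0\leq t\leq2\pi$, is contractible in $Sp(1)$.

Define a loop $\gamma_S$ in $\Diff_0(X)_D$ as follows. On the disc bundle of radius $1/2$ it is the rotation through $|e|t$. On the circle bundles of radius between $1/2$ and $1$ it runs through a contraction of $e^{it}$ in $Sp(1)$. Outside $N$ it is the identity.

Disjoint twisting spheres $S_1,\dots,S_r$ give loops with disjoint supports. Clutching produces a family over $(S^2)^r$ with structure group $\Diff_0(X)_D$. The following computation is also carried out in the Appendix.

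\begin{lemma}\label{twist}
Let $r\leq2$, $e_j=S_j\cdot S_j$ and $a_j=c\cdot S_j$. For this family,
$$\langle s_r(c),[(S^2)^r]\rangle=\pm\prod_{j=1}^r\frac{a_j(a_j^2-e_j^2)}{24|e_j|}.$$
In particular this number is non-zero if $|a_j|>2$ for all $j$.
\end{lemma}

\section{Proof of Theorem \ref{main}}

In this section $r\geq 0$ is an integer and $c\in L$ is a characteristic class with
\begin{equation}\label{square}
c^2=\sigma+8-8r .
\end{equation}
The index $\cD$ then has rank $1-r$.

\subsection{Seiberg--Witten invariants of families}

We recall what we need from \cite{LL} and \cite{BK}. Let $E\to B$ be a marked family with a lift of $c$, where $B$ is a closed oriented manifold of dimension $k-1+2r$. A fiberwise metric $g$ has a period map $\Pi:B\to\Gr$, which sends $b$ to the space of self-dual harmonic forms of $g_b$.

Perturb the Seiberg--Witten equations by a family $\eta$ of self-dual forms with harmonic parts $\eta^h$. There is a reducible solution over $b$ exactly when $2\pi c_{\Pi(b)}-\eta_b^h=0$. If this never happens, then trivializing and normalizing this section gives a map
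$$\phi:B\to S^{k-1},$$
whose homotopy class is called the chamber. Every map occurs in this way. By \eqref{square}, for generic $\eta$ the parametrized moduli space is a finite set. Its signed count $SW(E,c,\phi)$ depends on $(g,\eta)$ only through the chamber.

For a metric $g$ on $X$ with scalar curvature $s_g$, put
$$\kappa(g)=\frac{\|s_g\|_{L^2}}{4\pi\sqrt2}.$$
Let $\iota\in H^{k-1}(S^{k-1};\Z)$ be the Poincar\'e dual of a point. For $k=1$ it is the characteristic function of one of the two points.

\begin{lemma}\label{formulae}
The invariant has the following properties.
\begin{itemize}
\item Cobordism {\rm(\cite{LL})}. If $B$ bounds a compact oriented manifold over which the marked family, the lift and $\phi$ extend, then $SW(E,c,\phi)=0$.

\item Vanishing {\rm(\cite{Wi}, \cite{Le})}. If $|c_{\Pi(b)}|>\kappa(g_b)$ for all $b\in B$, then the unperturbed equations have no solutions. Hence $SW(E,c,\phi_g)=0$ for $\phi_g=w_c\circ\Pi/|w_c\circ\Pi|$.

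\item Wall crossing {\rm(\cite{LL}, \cite{BK})}. For any two chambers,
\begin{equation}\label{wall}
SW(E,c,\phi)-SW(E,c,\psi)=\pm\langle(\phi^*\iota-\psi^*\iota)\cup s_r,[B]\rangle .
\end{equation}
\end{itemize}
\end{lemma}

Here is the meaning of \eqref{wall}. A generic path between the two chambers meets the reducibles along a closed $2r$-manifold, whose class in $B$ is dual to $\pm(\phi^*\iota-\psi^*\iota)$. The invariant jumps at the points of this manifold where the Dirac operator has a kernel. Since $\cD$ has rank $1-r$, these points are counted by $s_r$.

We will prove the following sharper statement, which allows other groups in place of $\TDiff(X)$.

\begin{theorem}\label{refined}
Let $c$ satisfy \eqref{square} and let $\Lambda$ be adapted to $c$. Let $\cG\subset\Diff(X)$ be a subgroup which contains $\Diff_0(X)$ and has image $\Lambda$ in $O(L)$, and put $\cT=\cG\cap\TDiff(X)$. If $s_r(c)$ is non-zero on $B\cT_D$, then $H_j(B\cT;\Q)$ is infinite dimensional for some $j\leq k-1+2r$.
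\end{theorem}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{refined}]
Take $r$ as in \eqref{kr}. Since $\sigma\leq0$, we have $\sigma+8-8r<0$.

An indefinite unimodular lattice of rank at least $3$ splits as $L'\oplus U$, where $U$ has a basis $x,y$ with $x^2=y^2=0$ and $x\cdot y=1$. If $c'\in L'$ is characteristic, then $c'+2x+2my$ is characteristic in $L$ and has square $c'^2+8m$. As $c'^2\equiv\sigma \pmod 8$, some characteristic class $c_0$ satisfies \eqref{square}.

Apply Lemma \ref{exist} to $\Gamma(X)$, $c_0$ and the classes of the twisting spheres. The resulting class $c$ is characteristic and satisfies \eqref{square}, and $s_r(c)\neq0$ by Lemma \ref{twist}. Now apply Theorem \ref{refined} with $\cG$ the full preimage of $\Lambda$, for which $\cT=\TDiff(X)$.
\end{proof}

\subsection{Cycles lying over a flat}

Suppose that $\Lambda=\Z^k$ acts on a space $\tilde P$ and that $u:\tilde P\to\R^k$ is equivariant. For a compact set $K\subset\tilde P$ and $\rho>0$ we write
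$$Y=\Lambda K,\qquad Y_\rho=\{y\in Y: |u(y)|\geq\rho\}.$$
Let $\theta$ be a generator of $H^k(\R^k,\R^k\setminus0;\Z)$. All of the gauge theory is contained in the next statement.

\begin{prop}\label{vanish}
Let $c$ satisfy \eqref{square} and let $\Lambda$ be adapted to $c$. Let $E\to P$ be a bundle with fiber $X$ and a continuous fiberwise metric, whose structure group acts on $L$ through $\Lambda$. Let $\tilde P\to P$ be the associated $\Lambda$-covering, over which $E$ becomes a marked family.

Given $u$ and $K$ as above, there is $\rho>0$ with the following property. For every compact oriented $(k+2r)$-manifold $B$, every map $f:(B,\partial B)\to(Y,Y_\rho)$ and every lift of $c$ to $f^*E$,
$$\langle (uf)^*\theta\cup s_r,[B,\partial B]\rangle=0 .$$
\end{prop}

On the other hand, finite dimensional homology produces cycles on which this pairing does not vanish.

\begin{lemma}\label{duality}
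Let $\Lambda=\Z^k$ act freely and cellularly on a connected CW complex $F$. Let $\tilde P=\R^k\times F$ with the diagonal action, and let $u$ be the first projection. Suppose that $H_q(F;\Q)$ is finite dimensional for $q\leq m+k-1$, and let $z\in H_m(F;\Q)$.

Then there is a compact $K\subset\tilde P$ such that, for every $\rho>0$, some class in $H_{m+k}(Y,Y_\rho;\Q)$ maps to $z$ in
$$H_{m+k}\big((\R^k,\R^k\setminus0)\times F;\Q\big)\cong H_m(F;\Q).$$
\end{lemma}

\begin{proof}
Let $M$ be the $\Lambda$-module of all functions $\Lambda\to\Q$. The quotient $P=\tilde P/\Lambda$ is a bundle over the torus $T^k$ with fiber $F$. Its Serre spectral sequence with local coefficients $M$ has
$$E^2_{p,q}=H_p\big(\Lambda;H_q(F;\Q)\otimes M\big)\cong H^{k-p}\big(\Lambda;H_q(F;\Q)\otimes M\big),$$
where the isomorphism is Poincar\'e duality on $T^k$.

If $H_q(F;\Q)$ is finite dimensional, the coefficient module is the module of all functions $\Lambda\to H_q(F;\Q)$, which is coinduced. In that case $E^2_{p,q}=0$ for $p\neq k$, and evaluation at the identity of $\Lambda$ gives $E^2_{k,q}\cong H_q(F;\Q)$.

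The differentials leaving $E_{k,m}$ have targets $E_{k-i,m+i-1}$ with $2\leq i\leq k$. These targets vanish by hypothesis. So the edge homomorphism
$$H_{m+k}(P;M)\to E^2_{k,m}\cong H_m(F;\Q)$$
is onto. Concretely, if $F_0$ is the fiber over $0\in T^k$, this homomorphism is the map to $H_{m+k}(P,P\setminus F_0;M)\cong H_m(F;\Q)\otimes M$ followed by evaluation at the identity.

Choose a singular cycle with coefficients in $M$ which maps to $z$. It is a formal sum
$$\sum_{i}\sum_{\lambda\in\Lambda}a_i(\lambda)\,\lambda\tau_i$$
of the translates of finitely many singular simplices $\tau_i$ in $\tilde P$. Let $K$ be the union of their images. Only finitely many translates meet $\{|u|<\rho\}$. Discarding the others leaves a relative cycle of $(Y,Y_\rho)$. By the description of the edge homomorphism, its class maps to $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{refined} assuming Proposition \ref{vanish}]
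Suppose that $H_j(B\cT;\Q)$ is finite dimensional for all $j\leq k-1+2r$.

We first pass to $\cT_D$. The group $\cT$ contains $\Diff_0(X)$, so it acts transitively on the orientation-preserving embeddings of a disc in $X$. Hence $B\cT_D$ is weakly equivalent to the oriented vertical frame bundle of the universal family over $B\cT$. It is therefore obtained from $B\cT$ by a bundle with fiber $X$, followed by a principal $SO(4)$-bundle. In both bundles the monodromy on the rational homology of the fiber is trivial. By the Serre spectral sequence, $H_j(B\cT_D;\Q)$ is finite dimensional in the same range.

The same transitivity shows that $\cG_D\to\Lambda$ is onto. Choose a CW model of $B\cG_D$ and let $F$ be the corresponding $\Lambda$-covering, so that $F\simeq B\cT_D$. Choose a fiberwise metric on the universal family over $B\cG_D$, and pull both back to $P=(\R^k\times F)/\Lambda$.

Take $z\in H_{2r}(F;\Q)$ with $\langle s_r(c),z\rangle\neq0$. Lemma \ref{duality} with $m=2r$ provides $K$, and Proposition \ref{vanish} then provides $\rho$. A positive multiple, say $N$ times, of the resulting class in $H_{k+2r}(Y,Y_\rho;\Q)$ is represented by a map $f:(B,\partial B)\to(Y,Y_\rho)$ from a compact oriented manifold \cite{CF}. The family over $B$ is pulled back from $F$, so it carries the canonical lift of $c$. For this lift,
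$$\langle (uf)^*\theta\cup s_r,[B,\partial B]\rangle=\pm N\langle s_r(c),z\rangle\neq0 .$$
This contradicts Proposition \ref{vanish}.
\end{proof}

\subsection{Proof of Proposition \ref{vanish}}

The fibers over $y$ and $\lambda y$ are the same Riemannian manifold, with markings which differ by $\lambda$. So the period map $\Pi:\tilde P\to\Gr$ is equivariant and the function $\kappa$ is invariant. Let $\cF$ be as in Lemma \ref{flat}. Moving along geodesics gives an equivariant homotopy $\Pi_t$ from $\Pi_0=\Pi$ to $\Pi_1=\cF\circ u$.

The set $\{\Pi_t(y): y\in K,\ 0\leq t\leq1\}$ is compact. If $y\in K$ and $\lambda y\in Y_\rho$, then $|\lambda|\geq\rho-\max_K|u|$. By Lemma \ref{flat}(2) we can therefore choose $\rho$ so large that
\begin{equation}\label{far}
|c_{\Pi_t(y)}|>\max_K\kappa=\max_Y\kappa\qquad\text{for all } y\in Y_\rho,\ 0\leq t\leq1 .
\end{equation}

Now let $B$, $f$ and a lift of $c$ be given. As \eqref{far} is a strict inequality, it continues to hold over $\partial B$ when the metrics are approximated by a smooth family. The closed manifold $\partial B$ has dimension $k-1+2r$, and we compare two chambers over it.

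The first is a constant map $\psi$, chosen so that $\psi^*\iota=0$. It extends over $B$, so its invariant is zero by cobordism. The second is the chamber $\phi_g$ of the unperturbed equations. Its invariant is zero by \eqref{far} with $t=0$ and the vanishing property. The wall crossing formula \eqref{wall} now gives
$$\langle\phi_g^*\iota\cup s_r,[\partial B]\rangle=0 .$$

By \eqref{far}, the maps $w_c\circ\Pi_t\circ f$ do not vanish on $\partial B$. So $\phi_g$ is homotopic to the normalization of $(w_c\circ\cF)\circ uf$. Since $w_c\circ\cF$ is a homeomorphism fixing $0$, the coboundary of $\phi_g^*\iota$ in $H^k(B,\partial B)$ is $\pm(uf)^*\theta$. The class $s_r$ is defined on all of $B$, and therefore
$$\langle (uf)^*\theta\cup s_r,[B,\partial B]\rangle=\pm\langle\phi_g^*\iota\cup s_r,[\partial B]\rangle=0 .$$
This finishes the proof. \qed

\section{Applications}\label{applications}

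We will use Wall's theorem \cite{Wa}: if $M$ is closed and simply connected, and its form is indefinite or has rank at most $8$, then every automorphism of the intersection form of $M\#(S^2\times S^2)$ is induced by a diffeomorphism.

\subsection{Proof of Theorem \ref{homotopy}}

Let $Z=\CP\#2\CPb$, with standard basis $h,E_1,E_2$, and put $W=E_1+E_2$. Consider the isometry
$$t(h)=3h+2E_1+2E_2,\quad t(E_1)=2h+2E_1+E_2,\quad t(E_2)=2h+E_1+2E_2 .$$
It fixes $E_1-E_2$ and preserves the orthogonal plane spanned by $h$ and $W$. In that plane the null vectors $v_\pm=h\pm W/\sqrt2$ are eigenvectors, with eigenvalues $\alpha^{\pm1}$ where $\alpha=3+2\sqrt2$. Hence
\begin{equation}\label{orbit}
t^m(h+W)=\frac{\sqrt2+1}{2}\,\alpha^mv_+-\frac{\sqrt2-1}{2}\,\alpha^{-m}v_- .
\end{equation}
Since $Z\cong\CPb\#(S^2\times S^2)$, Wall's theorem realizes $t$ by a diffeomorphism. After an isotopy we may assume that it is the identity near a disc.

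Write $X$ as a connected sum of $p$ copies of $Z$ and $q-2p$ copies of $\CPb$. We obtain commuting diffeomorphisms $f_1,\dots,f_p$ of $X$, supported in the different copies of $Z$ and inducing isometries $t_1,\dots,t_p$. Let $c$ be the sum of all the standard basis vectors of $L$. It is characteristic and $c^2=\sigma$, so \eqref{square} holds with $r=1$. Its component in each of the $p$ planes is $h+W$, of square $-1$. Thus $\Lambda=\langle t_1,\dots,t_p\rangle$ is adapted to $c$, and hence to every class in $\Lambda c$. Let $S$ be the exceptional sphere in the class $E_1$ of the first copy of $Z$.

\begin{proof}[Proof of a)]
Let $\cG$ be generated by $\Diff_0(X)$ and the $f_i$. Since the $f_i$ commute and $\Lambda$ is free abelian on the $t_i$, we have $\cT=\Diff_0(X)$. From $t(h+W)=7h+5W$ we get $|t_1c\cdot S|=5$. By Lemma \ref{twist}, $s_1(t_1c)$ is non-zero on $B\cT_D$.

Theorem \ref{refined} shows that $H_j(B\Diff_0(X);\Q)$ is infinite dimensional for some $j\leq p+1$. The space $B\Diff_0(X)$ is simply connected. By Serre's theory, one of its homotopy groups in degrees $2,\dots,p+1$ has infinite rank.
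\end{proof}

\begin{proof}[Proof of b)]
Here $k=1$, and we write $f=f_1$ and $t=t_1$. A loop $\gamma\in\pi_1\Diff(X)$ defines a marked family $E_\gamma\to S^2$.

For a marked family over a base $B$ homotopy equivalent to a connected 2-complex, every characteristic class has a lift, because the obstruction lies in $H^3(B;\Z)$. Two lifts differ by a line bundle pulled back from $B$. Such a change affects neither the moduli space nor $s_1$, as $\cD$ has rank zero.

Over $S^2$ there are two chambers. Call them $+$ and $-$, where $+$ points into the component of the positive cone containing $h$. Define
$$a_m(\gamma)=SW(E_\gamma,t^mc,+),\qquad m\in\Z .$$
Applying the cobordism property to $S^3$ with three balls removed shows that
$$a=(a_m):\pi_1\Diff(X)\to\Z^{\Z}$$
is a homomorphism. Conjugation by $f$ changes only the marking of $E_\gamma$, and $t$ preserves the component containing $h$. Hence
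\begin{equation}\label{shift}
a_m(f^l\gamma f^{-l})=a_{m-l}(\gamma).
\end{equation}

Fix a fiberwise metric on $E_\gamma$. Let $\omega_b$ be the self-dual harmonic class over $b\in S^2$ which has square one and lies in the component of $h$. The numbers $v_\pm\cdot\omega_b$ are positive. By \eqref{orbit}, $t^mc\cdot\omega_b\to\pm\infty$ as $m\to\pm\infty$, uniformly in $b$. So the vanishing property applies in the chamber $+$ for $m\gg0$ and in the chamber $-$ for $m\ll0$. Together with \eqref{wall}, this gives
$$a_m(\gamma)=0\quad\text{for } m\gg0,\qquad a_m(\gamma)=\pm\langle s_1,[S^2]\rangle\quad\text{for } m\ll0,$$
where $s_1$ is formed with a lift of $t^mc$.

Take $\gamma=\gamma_S$. By \eqref{orbit}, $|t^mc\cdot S|\to\infty$ as $m\to-\infty$. Lemma \ref{twist} then shows that $a_m(\gamma_S)\neq0$ for $m\ll0$. Thus the sequence $a(\gamma_S)$ has a last non-zero term. By \eqref{shift}, the sequences $a(f^l\gamma_Sf^{-l})$, $l\in\Z$, have their last non-zero terms in different places. They are therefore linearly independent.

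Finally, $\pi_1\Diff(X)$ is countable, because $\Diff(X)$ is separable, metrizable and locally contractible. Countable subgroups of $\Z^\Z$ are free \cite{Sp}. So $a$ maps the abelian group $\pi_1\Diff(X)$ onto a free abelian group of infinite rank, and this surjection splits.
\end{proof}

\subsection{Standard manifolds and mapping class groups}

\begin{cor}\label{standard}
None of the following manifolds has finite type.
\begin{itemize}
\item $M\#(S^2\times S^2)$ and $M\#\CP\#\CPb$, where $H_1(M;\Z)=0$ and $b_2(M)\geq1$.
\item Any connected sum of copies of $\CP$, $\CPb$, $S^2\times S^2$, $K3$ and $\overline{K3}$ which is indefinite and has $b_2\geq3$.
\end{itemize}
If $X=M\#(S^2\times S^2)$ with $M$ simply connected and indefinite, then $H_j(B\TDiff(X);\Q)$ is infinite dimensional for some $j\leq k+3$.
\end{cor}

\begin{proof}
Each of $S^2\times S^2$, $\CP\#\CPb$, $K3$ and $\overline{K3}$ contains two disjoint twisting spheres. In $S^2\times S^2$ they are the diagonal and the antidiagonal. So Theorem \ref{main} applies. In the last statement $\Gamma(X)=O(L)$ by Wall's theorem.
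\end{proof}

The last statement covers $\#^g(S^2\times S^2)$ for $g\geq2$, and $p\CP\#q\CPb$ for $p,q\geq2$.

When $k=2$ and $r=0$, Theorem \ref{main} is a statement about the mapping class group alone, since $H_1(B\TDiff(X);\Z)$ is the abelianization of $\pi_0\TDiff(X)$.

\begin{cor}
If $b^+(X)=2$ and $b^-(X)\geq11$, then either $\Gamma(X)$ has infinite index in $O(L)$, or the abelianization of the Torelli group $\pi_0\TDiff(X)$ has infinite rank.
\end{cor}

For the standard smooth structure on $2\CP\#q\CPb$ with $q\geq 10$, the second alternative was proved in \cite{BT}. The corollary holds for every smooth structure in its range.

Proposition \ref{vanish} also obstructs Nielsen realization, even after passing to a subgroup of finite index. For the $K3$ surface, compare \cite{GKT}.

\begin{cor}
Suppose that $L$ is indefinite and $|\sigma|\geq9$. Then $O(L)$ has a subgroup $\Lambda\cong\Z^k$ such that no subgroup of finite index in $\Lambda$ is the monodromy group of a smooth $X$-bundle over $T^k$. In particular, no subgroup of finite index in $O(L)$ lifts to $\Diff(X)$.
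\end{cor}

\begin{proof}
As in the proof of Theorem \ref{main}, choose $c$ satisfying \eqref{square} with $r=0$, and a subgroup $\Lambda$ adapted to $c$. Suppose that such a bundle exists. After passing to a finite cover of $T^k$, its monodromy is an isomorphism onto $\langle t_1^m,\dots,t_k^m\rangle$ for some $m\geq1$. This subgroup is again adapted to $c$.

In Proposition \ref{vanish} we may then take $\tilde P=Y=\R^k$, with $u$ the identity, and $B$ the ball of radius $\rho$. A lift of $c$ exists because $B$ is contractible. The pairing equals $\pm1$, which is a contradiction.

A lift to $\Diff(X)$ of a finite index subgroup of $O(L)$ would restrict to a finite index subgroup of $\Lambda$, and would give a flat bundle of the excluded kind.
\end{proof}

In Theorem \ref{main} the spheres serve only to make $s_r(c)$ non-zero. We expect that they are unnecessary, but we have no proof of this.

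\begin{conj}\label{conj}
If $O(L)$ is infinite, then $X$ does not have finite type.
\end{conj}

By Theorem \ref{main}, a counterexample would have $|\sigma|\leq8$. It would contain no twisting sphere if $\sigma\neq0$, and no two disjoint ones if $\sigma=0$.

\appendix
\section{Proofs of Lemmas \ref{exist} and \ref{twist}}

\begin{proof}[Proof of Lemma \ref{exist}]
The lattice $L\oplus\langle1\rangle\oplus\langle-1\rangle$ is odd and indefinite, hence diagonal. By Witt cancellation, $L\otimes\Q\cong k\langle1\rangle\oplus n\langle-1\rangle$.

Since $n\geq2$, we can divide $n\langle-1\rangle$ into blocks of rank two and three. These have the orthogonal bases
$$(1,1),\ (1,-1)\qquad\text{and}\qquad(1,-1,0),\ (1,1,1),\ (1,1,-2),$$
whose vectors have squares $-2$, $-3$ or $-6$. As $k\leq n$, we obtain mutually orthogonal rational planes
$$P_i^0\cong\langle1\rangle\oplus\langle-d_i\rangle,\qquad d_i\in\{2,3,6\},\quad 1\leq i\leq k .$$

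Next we move these planes into general position. Consider the following conditions on $g\in O(V)$.
\begin{enumerate}
\item The component of $g^{-1}c_0$ in each $P_i^0$ has negative square.
\item No $g^{-1}S_j$ is orthogonal to $P_1^0$.
\end{enumerate}
By Witt's theorem, $O(V)$ acts transitively on the vectors of any given non-zero square. So (1) defines a non-empty open set. Condition (2) defines an open dense set, because the orbit map of $S_j$ is a submersion onto a hypersurface in $V$, while $(P_1^0)^\perp$ has codimension two. The rational isometries are dense in $O(V)$, since $O(V)$ is generated by reflections. So some rational $g$ satisfies both conditions, and we put $P_i=gP_i^0$.

Let $x,y$ be a rational orthogonal basis of $P_i$ with $x^2=1$ and $y^2=-d_i$. Choose positive integers $a,b$ solving Pell's equation $a^2-d_ib^2=1$. The map
$$x\mapsto ax+by,\qquad y\mapsto d_ibx+ay,$$
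extended by the identity on $P_i^\perp$, is an isometry. On $P_i$ it has eigenvalues $a\pm b\sqrt{d_i}>0$. It preserves a lattice $L'$ commensurable with $L$. For some $N$ the lattice $L$ is one of the finitely many lattices between $NL'$ and $N^{-1}L'$, and the isometry permutes these. Hence some power of it preserves $L$, and a further power $t_i$ lies in $\Gamma$. The group $\Lambda=\langle t_1,\dots,t_k\rangle$ is adapted to $c_0$.

The plane $P_1$ has no non-zero rational null vector, since $d_1$ is not a square. The components of $c_0$ and $S_j$ in $P_1$ are rational and non-zero, so they do not lie on an eigenline of $t_1$. It follows that
$$t_1^mc_0\cdot S_j=A_j\beta^m+B_j\beta^{-m}+C_j$$
with $\beta>1$ and $A_j\neq0$. For large $m$, the class $c=t_1^mc_0$ has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{twist}]
There is nothing to prove for $r=0$.

{\bf Case $r=1$.} We drop the index $j$. The loop $\gamma_S$ fixes $S$ pointwise, so the total space $E$ contains $S^2\times S$. Let $x$ and $y$ be the generators of $H^2(S)$ and $H^2(S^2)$. The normal bundle of $S^2\times S$ in $E$ has Euler class $\nu=ex\pm|e|y$. The restriction of $p_1(T^v)$ to $S^2\times S$ is $(2x)^2+\nu^2=\nu^2$. So the Poincar\'e dual $\xi$ of $S^2\times S$ satisfies
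\begin{equation}\label{cubic}
\int_E\xi^3=\int_E\xi\,p_1(T^v)=\int_{S^2\times S}\nu^2=\pm2e|e| .
\end{equation}

Over $\R$ write $c=\frac ae[S]+c'$. Then $c'\cdot S=0$, so $c'$ is represented by a closed form supported outside $N$. The family is a product outside $N$, so this form extends to $E$. We have
$$\tilde c=\frac ae\,\xi+c',$$
because both sides restrict to $c$ on a fiber and vanish on the section.

Represent $\xi$ by a form supported in the $N$-subbundle. Choose a connection on $T^v$ which is pulled back from $X$ outside that subbundle. Then $\xi c'=0$. The 6-forms $c'^3$ and $c'p_1(T^v)$ vanish too, since they are pulled back from $X$. By \eqref{index} and \eqref{cubic},
$$\langle\ch_1\cD,[S^2]\rangle=\frac1{48}\int_E\big(\tilde c^3-\tilde c\,p_1(T^v)\big)
=\pm\frac{2e|e|}{48}\Big(\frac{a^3}{e^3}-\frac ae\Big)=\pm\frac{a(a^2-e^2)}{24|e|}.$$
Since $s_1=-\ch_1\cD$, this is the claim.

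{\bf Case $r=2$.} Restricting to the two factors of $S^2\times S^2$ gives
$$\ch_1\cD=m_1y_1+m_2y_2,$$
where $y_1,y_2$ are the generators of the two factors and $m_j$ is the number just computed for $S_j$.

Divide $E$ into the $N_1$-subbundle, the $N_2$-subbundle and the rest. The $N_j$-subbundle is pulled back from a 6-manifold, namely the corresponding bundle over the $j$-th factor. The rest is pulled back from a subset of $X$. As in the first case, we can choose a form representing $\tilde c$ and a connection on $T^v$ which are pulled back in the same way over each piece. The 8-form part of $e^{\tilde c/2}\hat A(T^v)$ then vanishes identically, so $\ch_2\cD=0$. Therefore
$$s_2=c_2(-\cD)=\tfrac12(\ch_1\cD)^2+\ch_2\cD=m_1m_2\,y_1y_2 .\qedhere$$
\end{proof}

\end{document}
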